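\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\renewcommand{\H}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\begin{document}

\title[Odd cycles and maps to $L^1$]{Metric differentiation, odd cycles
and maps to~$L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger and Kleiner proved that at almost every point, the blow-ups of the
distance induced by a Lipschitz map from the Heisenberg group to $L^1$
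converge to a semi-norm on the abelianization. We give a short,
self-contained proof of this theorem. It applies one classical inequality
for $L^1$ metrics, the bicycle odd wheel inequality, to two central points
and the vertices of a large star polygon. This replaces both the
classification of monotone sets and the harmonic analysis in the original
proof. The same configuration also gives the $L^4$ vertical versus
horizontal inequality of Naor and Young.
\end{abstract}

\maketitle

{\small\tableofcontents}

\setlength{\parskip}{1ex}

\section{Introduction}
\label{sec-intro}

This paper concerns Lipschitz maps from the Heisenberg group to $L^1$, a
subject which owes much of its interest to its connection with the Sparsest
Cut problem \cite{leenaor}. Our purpose is to give an elementary proof of
the differentiation theorem of Cheeger and Kleiner \cite{ckmon}, in its
full strength. That theorem refines their earlier result \cite{ckbv} that
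the Heisenberg group has no bi-Lipschitz embedding in $L^1$.

\subsection*{An inequality for maps into $L^1$}
We use only one property of the target. If a pseudo-distance $\rho$ is
induced by a map into $L^1$, and $n\geq 3$ is odd, then any points $p$, $q$
and $x_j$, $j\in\Z/n\Z$, satisfy
\begin{equation}
\label{eqn-wheel}
\rho(p,q)\;\leq\;\sum_{j\in\Z/n\Z}
\Big(\rho(p,x_j)+\rho(q,x_j)-\rho(x_j,x_{j+1})\Big)\,.
\end{equation}
This expresses the fact that an odd cycle cannot be properly colored with
two colors; see Lemma \ref{lem-wheel}. It is the homogeneous form of the
bicycle odd wheel inequality of Barahona, Gr\"otschel and Mahjoub
\cite{bgm,bm}, and is one of the clique-web inequalities of Deza and
Laurent \cite{dezalaurent}. For $n=3$ it is the pentagonal inequality.

\subsection*{Lipschitz maps from the Heisenberg group}
We write $\H$ for the Heisenberg group, $d$ for its Carnot-Carath\'eodory
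distance, $s_\la$ for the dilation by $\la>0$, and
$\pi:\H\to\H/[\H,\H]\simeq\R^2$ for the abelianization. The
{\bf rescalings} at $x\in\H$ of a pseudo-distance $\rho$ on $\H$ are
$$
\rho_{x,\la}(g,h)\,=\,\frac1\la\,\rho(x\,s_\la g,\,x\,s_\la h)\,.
$$

\begin{theorem}[Cheeger-Kleiner \cite{ckmon}]
\label{thm-main}
Suppose $f:\H\to L^1$ is Lipschitz, and put
$\rho(g,h)=\|f(g)-f(h)\|_{L^1}$. Then to almost every $x\in\H$ one can
associate a semi-norm $\|\cdot\|_x$ on $\R^2$ for which
$$
\lim_{\la\to0}\;\rho_{x,\la}(g,h)\,=\,\|\pi(g)-\pi(h)\|_x\,,
$$
the convergence being uniform on compact subsets of $\H\times\H$.
Consequently, $f$ is bi-Lipschitz on no neighborhood of such a point.
\end{theorem}

\subsection*{Discussion of the proof}
We begin, as in \cite{ckmon}, with the metric differentiation theorem of
Pauls \cite{pauls}, and we include a proof of the case we need. It shows
that for almost every $x$, any subsequential limit of the $\rho_{x,\la}$
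restricts on each horizontal line to a multiple of $d$, where the multiple
depends only on the direction of the line. The problem is to show that the
limit vanishes on cosets of the center. Inequality (\ref{eqn-wheel}) is
preserved by limits and by averages. Since rotations fix the center, we may
average over them and assume that the multiple is the same in all
directions.

Let $p$ be the identity, and let $q$ be another central element. In the
horizontal plane through $p$, draw a regular star polygon of radius $R$
with an odd number $n$ of vertices $x_j$, so that consecutive vertices are
as nearly antipodal as possible. Up to a common factor, the three distances
in each summand of (\ref{eqn-wheel}) are
$$
R\,,\qquad R+O(R^{-3})\,,\qquad 2R+O(R/n^2)\,.
$$
The geometry of $\H$ enters through the error $R^{-3}$, whose counterpart in
Euclidean $3$-space is $R^{-1}$. The main terms cancel, so the distance
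from $p$ to $q$ is $O(n/R^3+R/n)$. Taking $R=\sqrt n\to\infty$, we find that
it is zero.

\subsection*{Comparison with earlier proofs}
The closest earlier argument is that of \cite{ckmon}, to which we owe the
reduction to a rigidity statement for blow-ups. There, the limit is realized
in $L^1$ using ultralimits and Kakutani's theorem, and is represented by a
measure on cuts. The cuts are shown to be monotone, monotone sets are
classified as half-spaces, and the non-vertical half-spaces are eliminated
using results of Strichartz \cite{strichartz} on convolution operators.
Rigot \cite{rigot} later shortened the measure-theoretic part of the
classification. Lemma \ref{lem-wheel} and Section \ref{sec-standard} replace
all of these steps.

The proof of nonembeddability in \cite{ckbv}, and its extension to all
nonabelian Carnot groups in \cite{eglnn}, depend on the structure theory of
sets of finite perimeter. The quantitative proofs use a stability theorem
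for monotone sets \cite{ckn}, or foliated corona decompositions \cite{ny}.
None of this is needed here. Beyond basic real analysis, we quote only the
Lebesgue density theorem and the existence of the speed of a Lipschitz
curve.

Lee and Raghavendra \cite{leeraghavendra} have combined differentiation
with the analysis of cuts on a finite configuration, in the setting of
series-parallel graphs. We know of no earlier application of
(\ref{eqn-wheel}) to the Heisenberg group.

\subsection*{Further results}
Since the configuration is finite, it can also be used without passing to a
blow-up. In Section \ref{sec-quantitative} this gives a short proof of the
main inequality of Naor and Young \cite{ny}, with its optimal exponent $4$.
That section is not used in the proof of Theorem \ref{thm-main}.

\subsection*{Organization of the paper}
In Section \ref{sec-prelim} we fix notation, and prove the metric
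differentiation lemma and (\ref{eqn-wheel}). Section \ref{sec-standard}
contains the new argument, and ends with the proof of Theorem
\ref{thm-main}. Section \ref{sec-quantitative} treats the quantitative
version.

\section{Preliminaries}
\label{sec-prelim}

The results in this section are known. We prove the two lemmas in order to
keep the paper self-contained.

\subsection{The Heisenberg group}
We use exponential coordinates, in which $\H=\CC\times\R$,
$$
(z,t)(z',t')\,=\,\big(z+z',\;t+t'+\tfrac12\im(\bar zz')\big)\,,
$$
and $\pi(z,t)=z\in\CC\simeq\R^2$. The identity is $o=(0,0)$, and the center
is $\{0\}\times\R$. For $v\in\CC$ we write $[v]=(v,0)$. A {\bf horizontal
pair} is a pair of the form $(g,g[v])$, and a {\bf line} is a set
$\{g[sv]\mid s\in\R\}$ with $v\neq0$. The {\bf dilations} and
{\bf rotations}
$$
s_\la(z,t)=(\la z,\la^2t)\,,\qquad r_\theta(z,t)=(e^{i\theta}z,t)
$$
are automorphisms.

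The distance $d$ is left invariant, induces the usual topology, is
multiplied by $\la$ under $s_\la$, and satisfies $d(g,g[v])=|v|$. Lebesgue
measure is invariant under left and right translations, and the measure of
a ball $B(x,r)$ is a constant times $r^4$. In particular the measure is
doubling, so almost every point of a measurable set is a density point with
respect to these balls \cite[Chapter 1]{heinonen}.

\subsection{Metric differentiation}
Let $\rho$ be a pseudo-distance on $\H$ with $\rho\leq L\,d$. Then
$\rho_{x,\la}\leq L\,d$ as well, so the rescalings are equicontinuous:
\begin{equation}
\label{eqn-equi}
|\rho_{x,\la}(g,h)-\rho_{x,\la}(g',h')|\,\leq\,L\,\big(d(g,g')+d(h,h')\big)\,.
\end{equation}
Recall that if $\gamma:\R\to (M,d_M)$ is a Lipschitz curve in a metric
space, then its speed
$\lim_{\la\to0}d_M(\gamma(s),\gamma(s+\la))/|\la|$ exists for almost every
$s$; see \cite{kirchheim} or \cite[Theorem 4.1.6]{ambrosiotilli}. By
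passing to the quotient, the same holds for pseudo-distances.

\begin{lemma}[Pauls \cite{pauls}]
\label{lem-diff}
For almost every $x\in\H$ there is a function $N_x:\CC\to[0,\infty)$, with
$N_x(sv)=sN_x(v)$ for $s>0$, such that
$$
\lim_{\la\to0}\;\rho_{x,\la}(g,g[v])\,=\,N_x(v)
\qquad\mbox{for all }g\in\H,\ v\in\CC\,.
$$
\end{lemma}

\begin{proof}
First fix $v$, and put $m_\la(y)=\rho(y,y[\la v])/\la$. This is continuous
in $(\la,y)$, and
$$
\rho_{x,\la}(g,g[v])\,=\,m_\la(x\,s_\la g)\,.
$$
For each $y$, the curve $s\mapsto y[sv]$ is Lipschitz with respect to
$\rho$, so the limit $m=\lim_{\la\to0}m_\la$ exists at $y[sv]$ for almost
every $s$. By Fubini's theorem and the right invariance of the measure, $m$
exists almost everywhere in $\H$. Apply Egorov's theorem to the sequence
$\sup_{\la<1/k}|m_\la-m|$. It shows that almost all of $\H$ is covered by
countably many compact sets $K$, on each of which $m_\la\to m$ uniformly. In
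particular, $m|_K$ is continuous.

Let $x\in K$ be a density point of $K$, and let $g\in\H$. For each
$\epsilon>0$, the ball $B(x\,s_\la g,\epsilon\la)$ occupies a fixed positive
fraction of $B(x,(d(o,g)+\epsilon)\la)$, so it meets $K$ when $\la$ is small.
Hence there are points $g_\la\to g$ such that $y_\la=x\,s_\la g_\la$ lies
in $K$. Since $y_\la\to x$,
$$
\rho_{x,\la}(g_\la,g_\la[v])\,=\,m_\la(y_\la)\,\to\,m(x)\,.
$$
As $g_\la[v]\to g[v]$, inequality (\ref{eqn-equi}) gives
$\rho_{x,\la}(g,g[v])\to m(x)$.

Thus for almost every $x$, and all $v$ in a fixed countable dense subset of
$\CC$, the limit of $\rho_{x,\la}(g,g[v])$ exists for every $g$ and is
independent of $g$. By (\ref{eqn-equi}), both assertions extend to all
$v\in\CC$. Call the limit $N_x(v)$. Its homogeneity follows from
$\rho_{x,\la}(o,[sv])=s\,\rho_{x,s\la}(o,[v])$.
\end{proof}

\subsection{$L^1$ metrics and odd cycles}

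\begin{definition}
A pseudo-distance satisfies the {\bf wheel inequalities} if
(\ref{eqn-wheel}) holds for every odd $n\geq3$ and all points $p,q,x_j$.
\end{definition}

Each wheel inequality is linear and involves finitely many points. The
property is therefore preserved by pullbacks, positive multiples, averages
and pointwise limits.

\begin{lemma}[\cite{bgm,bm}]
\label{lem-wheel}
The distance on $L^1$ satisfies the wheel inequalities.
\end{lemma}

\begin{proof}
By integration, it is enough to show that real numbers satisfy
$$
|p-q|+\sum_j|x_j-x_{j+1}|\;\leq\;\sum_j\big(|p-x_j|+|q-x_j|\big)\,.
$$
Since $|a-b|=\int_\R|\chi_{(s,\infty)}(a)-\chi_{(s,\infty)}(b)|\,ds$, we may
assume that all the numbers lie in $\{0,1\}$.

If $p=q$, sum the inequalities $|x_j-x_{j+1}|\leq|p-x_j|+|q-x_{j+1}|$. If
$p\neq q$, the right hand side equals $n$. The number of $j\in\Z/n\Z$ with
$x_j\neq x_{j+1}$ is even, hence at most $n-1$, so the left hand side is at
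most $n$.
\end{proof}

\section{Pseudo-distances which are standard on lines}
\label{sec-standard}

In this section we show that the wheel inequalities and the conclusion of
Lemma \ref{lem-diff} determine the blow-up. We first consider a
pseudo-distance $\si$ on $\H$ such that, for some constant $c\geq0$,
\begin{equation}
\label{eqn-standard}
\si(g,g[v])\,=\,c\,|v|\qquad\mbox{for all }g\in\H,\ v\in\CC\,.
\end{equation}

\subsection*{Nearly horizontal pairs}
The next estimate uses only the triangle inequality.

\begin{lemma}
\label{lem-nearly}
Suppose $\si$ satisfies (\ref{eqn-standard}). If $g^{-1}h=(w,t)$ and
$w\neq0$, then
$$
\big|\,\si(g,h)-c\,|w|\,\big|\;\leq\;\frac{8c\,t^2}{|w|^3}\,.
$$
\end{lemma}

\begin{proof}
Put $\beta=2t/|w|^2$. For every $a\in\R$ we have
$\im\big((a+i\beta)(1-a+i\beta)\big)=\beta$, and therefore
\begin{equation}
\label{eqn-factor}
(w,t)\,=\,[(a-i\beta)w]\;[(1-a+i\beta)w]\,.
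\end{equation}
So the point $g[(a-i\beta)w]$ forms a horizontal pair with each of $g$ and
$h$. Its $\si$-distances from them are $c|w|\sqrt{a^2+\beta^2}$ and
$c|w|\sqrt{(1-a)^2+\beta^2}$. The triangle inequality, with $a=\frac12$ and
with $a=2$, gives
\begin{align*}
\si(g,h)&\;\leq\;2c|w|\sqrt{\tfrac14+\beta^2}\;\leq\;c|w|\,(1+2\beta^2)\,,\\
\si(g,h)&\;\geq\;c|w|\big(\sqrt{4+\beta^2}-\sqrt{1+\beta^2}\big)
\;\geq\;c|w|\,(1-\tfrac12\beta^2)\,.
\end{align*}
Finally, $2|w|\beta^2=8t^2/|w|^3$.
\end{proof}

\subsection*{Collapse of the center}
We now bring in the star polygon.

\begin{proposition}
\label{prop-collapse}
If $\si$ satisfies (\ref{eqn-standard}) and the wheel inequalities, then
$\si(o,(0,t))=0$ for every $t\in\R$.
\end{proposition}

\begin{proof}
Let $n\geq3$ be odd, let $R>0$, and put $\zeta=-e^{i\pi/n}$. Because $n$ is
odd, $\zeta^n=1$, so we may define
\begin{equation}
\label{eqn-config}
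p=o\,,\qquad q=(0,t)\,,\qquad x_j=[R\zeta^j]\quad(j\in\Z/n\Z)\,.
\end{equation}
The pair $(p,x_j)$ is horizontal, and $q^{-1}x_j=(R\zeta^j,-t)$. By Lemma
\ref{lem-nearly},
$$
\si(p,x_j)\,=\,cR\,,\qquad
\si(q,x_j)\,\leq\,cR+\frac{8c\,t^2}{R^3}\,.
$$
Next, $x_j^{-1}x_{j+1}=(w_j,\tau)$, where
$$
|w_j|\,=\,\ell\,:=\,2R\cos\frac{\pi}{2n}\,,\qquad
\tau\,=\,\frac{R^2}2\,\sin\frac\pi n\,.
$$
Using $1-\cos u\leq u^2/2$, $\sin u\leq u$ and $\ell\geq\sqrt3\,R$, we get
\begin{equation}
\label{eqn-chord}
0\,\leq\,2R-\ell\,\leq\,\frac{3R}{n^2}\,,\qquad
\frac{8\tau^2}{\ell^3}\,\leq\,\frac{2\pi^2}{3\sqrt3}\,\frac{R}{n^2}
\,\leq\,\frac{4R}{n^2}\,.
\end{equation}
So Lemma \ref{lem-nearly} gives
$$
\si(x_j,x_{j+1})\,\geq\,2cR-\frac{7cR}{n^2}\,.
$$
Substituting the three estimates in (\ref{eqn-wheel}), we obtain
$$
\si(p,q)\;\leq\;c\left(\frac{8nt^2}{R^3}+\frac{7R}{n}\right).
$$
For $R=\sqrt n$ the right hand side is $c\,(8t^2+7)/\sqrt n$. Now let
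$n\to\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm-main}}
We have $\rho\leq\Lip(f)\,d$. Let $x$ and $N_x$ be as in Lemma
\ref{lem-diff}. By (\ref{eqn-equi}) and the Arzel\`a-Ascoli theorem, every
sequence $\la_k\to0$ has a subsequence along which $\rho_{x,\la_k}$
converges uniformly on compact sets. Let $\rho_\infty$ be any such limit.
It is a continuous pseudo-distance, it satisfies the wheel inequalities by
Lemma \ref{lem-wheel}, and
$$
\rho_\infty(g,g[v])\,=\,N_x(v)\qquad\mbox{for all }g\in\H,\ v\in\CC\,.
$$

Fix $y\in\H$, and define
$$
\si(g,h)\,=\,\frac1{2\pi}\int_0^{2\pi}
\rho_\infty(y\,r_\theta g,\;y\,r_\theta h)\,d\theta\,.
$$
This pseudo-distance also satisfies the wheel inequalities. Since
$r_\theta(g[v])=(r_\theta g)[e^{i\theta}v]$ and $N_x$ is homogeneous, it
satisfies (\ref{eqn-standard}) with
$c=\frac1{2\pi}\int_0^{2\pi}N_x(e^{i\theta})\,d\theta$. Rotations fix the
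center pointwise, so Proposition \ref{prop-collapse} yields
$$
\rho_\infty\big(y,\,y\,(0,t)\big)\,=\,\si\big(o,(0,t)\big)\,=\,0\,.
$$
This holds for all $y\in\H$ and $t\in\R$.

Given $g,h\in\H$, write $h=g\,[w]\,(0,t)$, where $w=\pi(h)-\pi(g)$. We have
just seen that $\rho_\infty(g[w],h)=0$, so
\begin{equation}
\label{eqn-limit}
\rho_\infty(g,h)\,=\,\rho_\infty(g,g[w])\,=\,N_x\big(\pi(h)-\pi(g)\big)\,.
\end{equation}
As $\rho_\infty$ is a pseudo-distance, (\ref{eqn-limit}) shows that $N_x$ is
even and subadditive. Hence $\|\cdot\|_x=N_x$ is a semi-norm. The right hand
side of (\ref{eqn-limit}) does not depend on the subsequence, so the whole
family $\rho_{x,\la}$ converges to it as $\la\to0$, uniformly on compact
sets.

In particular, $\rho_{x,\la}(o,(0,1))\to0$. If $f$ were bi-Lipschitz near
$x$, this quantity would be bounded away from zero for small $\la$.
\qed

\section{A quantitative version}
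\label{sec-quantitative}

Let $X$ and $Y$ be the left invariant vector fields generating the subgroups
$s\mapsto[s]$ and $s\mapsto[is]$. The following is the inequality in
\cite[Theorem 1.1]{ny}. Naor and Young also show that the exponent $4$
cannot be lowered; we do not reprove that assertion.

\begin{theorem}[Naor-Young \cite{ny}]
\label{thm-ny}
There is a constant $C$ with the following property. If $f:\H\to\R$ is
smooth and compactly supported, and
$V(t)=\int_\H|f(x\,(0,t))-f(x)|\,dx$, then
$$
\left(\int_0^\infty\Big(\frac{V(t)}{\sqrt t}\Big)^4\,\frac{dt}t\right)^{1/4}
\;\leq\;C\int_\H\big(|Xf|+|Yf|\big)\,dx\,.
$$
\end{theorem}

We repeat the proof of Proposition \ref{prop-collapse}, keeping track of the
failure of (\ref{eqn-standard}). The errors telescope over scales, as in
coarse differentiation \cite{efw} and in the bound on total non-monotonicity
in \cite{ckn}.

\begin{proof}
We may assume that $\int_\H(|Xf|+|Yf|)\,dx=1$. Put
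$$
\si(g,h)\,=\,\frac1{2\pi}\int_0^{2\pi}\!\!\int_\H
|f(x\,r_\theta g)-f(x\,r_\theta h)|\,dx\,d\theta\,.
$$
By Lemma \ref{lem-wheel}, $\si$ satisfies the wheel inequalities. It is
invariant under rotations and, as Lebesgue measure is right invariant, under
left translations. So $\si(g,g[v])=\phi(|v|)$ for some function $\phi$.
Integrating the derivative of $f$ along lines gives $\phi(r)\leq r$. The
triangle inequality on a line then shows that $\phi$ is $1$-Lipschitz, and
that $\phi(2r)\leq2\phi(r)$. Since $(0,a^2)=[a][ia][-a][-ia]$, we also have
$V(t)=\si(o,(0,t))\leq4\sqrt t$.

Define
$$
\Delta(R)\,=\,\frac{\phi(R/2)}{R/2}-\frac{\phi(4R)}{4R}\,\geq\,0\,.
$$
As $0\leq\phi(r)/r\leq1$, telescoping gives
\begin{equation}
\label{eqn-telescope}
\sum_{l\in\Z}\Delta(2^lb)\,\leq\,3\qquad\mbox{for every }b>0\,.
\end{equation}

Suppose $g^{-1}h=(w,t)$ with $w\neq0$. We apply (\ref{eqn-factor}) with
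$a=2$ and $a=\frac12$, as in Lemma \ref{lem-nearly}. Because $\phi$ is
$1$-Lipschitz, the result is
$$
\phi(2|w|)-\phi(|w|)-\frac{8t^2}{|w|^3}\;\leq\;\si(g,h)\;\leq\;
2\phi(|w|/2)+\frac{8t^2}{|w|^3}\,.
$$
For the configuration (\ref{eqn-config}), this and (\ref{eqn-chord}) give
$$
\si(p,x_j)=\phi(R)\,,\qquad \si(q,x_j)\leq2\phi(R/2)+\frac{8t^2}{R^3}\,,
$$
$$
\si(x_j,x_{j+1})\,\geq\,\phi(4R)-\phi(2R)-\frac{13R}{n^2}\,.
$$
Moreover,
$$
\phi(R)+2\phi(R/2)+\phi(2R)-\phi(4R)\,\leq\,8\phi(R/2)-\phi(4R)
\,=\,4R\,\Delta(R)\,.
$$
Hence (\ref{eqn-wheel}) implies
$$
V(t)\,\leq\,4nR\,\Delta(R)+\frac{8nt^2}{R^3}+\frac{13R}n\,.
$$
For an integer $m\geq1$, take $R=2^m\sqrt t$ and $n=4^m+1$. Since
$4^m\leq n\leq\frac54\cdot4^m$, we get
\begin{equation}
\label{eqn-onescale}
\frac{V(t)}{\sqrt t}\;\leq\;5\cdot8^m\,\Delta(2^m\sqrt t)+23\cdot2^{-m}\,.
\end{equation}

Fix $b\in[1,2)$, and for $k\in\Z$ let $u_k$ be the value of $V(t)/\sqrt t$
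at $t=4^kb^2$. Whenever $u_k>0$, let $m_k$ be the integer with
$$
46\cdot2^{-m_k}\,\leq\,u_k\,<\,92\cdot2^{-m_k}\,.
$$
Then $m_k\geq1$ because $u_k\leq4$, and (\ref{eqn-onescale}) implies
$16^{-m_k}\leq\Delta(2^{k+m_k}b)$. For a given $l$, the indices $k$ with
$k+m_k=l$ have distinct values of $m_k$. Comparing with a geometric series,
we see that the sum of $16^{-m_k}$ over these indices is at most
$2\Delta(2^lb)$. By (\ref{eqn-telescope}),
$$
\sum_{k\in\Z}u_k^4\;\leq\;92^4\sum_{k:\,u_k>0}16^{-m_k}\;\leq\;6\cdot92^4\,.
$$
Integrating over $b\in[1,2)$ with respect to $2\,db/b$ completes the proof.
\end{proof}

\end{document}
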